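\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sF}{\mathsf F}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\varepsilon}

\title{A Parisi formula for multidimensional projection pursuit\\ with stable algorithms}
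\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $n$ standard Gaussian points in $\R^d$, with $n/d\to\alpha$. For every fixed $m$, we determine the empirical laws of the $m$-dimensional projections of these points that a stable algorithm can find. The best value that such algorithms reach in the associated optimization problem is given by a matrix Parisi formula, and approximate message passing attains it. For $m=1$, this is the zero temperature Parisi formula of the spherical perceptron with the monotonicity of the order parameter removed.
\end{abstract}

\section{Introduction}

This paper applies a construction that Bose and Ekren \cite{BE} developed for the multi-asset Kyle--Back model to an algorithmic question in high-dimensional statistics. We describe all the low-dimensional projections of a Gaussian point cloud that stable algorithms can find, and we prove a Parisi formula for the resulting algorithmic threshold.

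Projection pursuit \cite{FT} searches a data set for non-Gaussian projections. In its null model, the data $g_1,\dots,g_n$ are independent standard Gaussian vectors of $\R^d$. If $n/d\to\infty$, all projections of fixed dimension $m$ look Gaussian \cite{DF}. If $n/d\to\alpha\in(0,\infty)$, exceptional projections appear \cite{BKN,MZ22}. Finding them is closely related to the problem
\begin{equation}\label{eq:opt}
\text{maximize}\quad \frac1n\sum_{i=1}^n h(W^\top g_i)\quad\text{over } W\in\R^{d\times m}\text{ with }W^\top W=I_m .
\end{equation}
For $m=1$ this is the spherical perceptron \cite{Ga,FP}, whose free energy was recently determined in \cite{OAI}. For $m\ge2$ it includes the fitting of two-layer networks with $m$ orthonormal hidden units.

Efficient algorithms are not expected to reach the maximum in \eqref{eq:opt} in general. In mean-field spin glasses, incremental algorithms \cite{Su,Mo,EMS} reach a value given by Parisi's functional minimized over order parameters that need not be monotone, and Lipschitz algorithms cannot do better \cite{HS}. El Alaoui and Sellke \cite{ES} adapted these algorithms to the negative perceptron under a replica symmetry breaking assumption.

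Two works are closest to ours. Montanari and Zhou \cite{MZ24} ask which $m$-dimensional projections can be found in polynomial time. For every $m$ they obtain an inner bound from a two-stage approximate message passing (AMP) algorithm, and they expect AMP to be optimal. For $m=1$ they derive a Parisi-type dual for the value of their algorithm; see \cite{MZ26} for supervised problems. Huang, Sellke and Sun \cite{HSS} settle the case of one direction, on the sphere and on the cube, for algorithms with a dimension-free Lipschitz constant. Their answer is a stochastic control problem with a drift, a volatility and an auxiliary function, and their hardness proof uses the branching overlap gap property. To our knowledge, two questions remained open: the exact description for $m\ge2$, and an unconditional Parisi formula for the threshold, even for $m=1$.

We answer both. The laws that can be found are those of $Z_1+A$, where $Z$ is a Gaussian martingale and, at every time, the mean conditional covariance of $A$ is at most $1/\alpha$ times that of $Z_1$ (Theorem \ref{thm:main}). The threshold is given by Theorem \ref{thm:parisi} and, for $m=1$, by Corollary \ref{cor:one}. Our class of algorithms allows Lipschitz constants up to $o(\sqrt n)$ times the dimension-free ones.

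There are two difficulties. The first is that the control problem behind the threshold has a fully nonlinear Bellman equation. In one dimension, \cite{EMS,MZ24} relate such equations to Parisi's by a Legendre transform, after a regularity analysis. The multi-asset Kyle--Back model has a similar obstacle, and the idea of \cite{BE} is not to study the nonlinear equation at all. One starts from an explicit function $E$, takes its inf-convolution with a quadratic form, and reads the solution from the first order condition of the minimizer. We use this construction with a general decreasing matrix in place of the risk aversion term of \cite{BE}. It gives the optimal control and the duality in every dimension, with no regularity theory.

The second difficulty is the upper bound. We split each projection $W^\top g_i$ into a Gaussian cavity field and a divergence term. The divergence lowers the Hermite degree of $W$ by one and the cavity field raises it by one, so the first is the easier of the two to predict from a noisy copy of the data. This comparison is exactly our constraint, and it does not depend on $m$. Interpolating between correlated instances and using overlap concentration is an idea of \cite{HS}, and the use of the divergence comes from Stein's formula, as in \cite{BZ}. Related optimality results for AMP among low-degree polynomials are in \cite{FJSW}.

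Our hardness statements concern stable algorithms, not all polynomial-time ones, and we do not treat the cube.

Section \ref{s:setup} sets up the problem and Section \ref{s:prelim} contains the duality. The main theorems are in Section \ref{s:main}, their consequences in Section \ref{s:ex}, and the remaining proofs in Section \ref{s:proofs}.

\subsection{Notations}
We write $\cS^m_{\ge0}$ and $\cS^m_{>0}$ for the positive semidefinite and positive definite $m\times m$ matrices, ordered by $\preceq$, and $I=I_m$. The Euclidean, Frobenius and Hilbert--Schmidt norms are denoted by $|\cdot|$, and the operator norm by $\|\cdot\|$. For $x\in\R^m$ and $K\in\cS^m_{>0}$, we set $x^{\otimes2}=xx^\top$ and $|x|_K^2=x^\top K^{-1}x$. The differential is denoted by $D$; for scalar functions we identify it with the gradient. $\BL$ is the space of bounded Lipschitz functions on $\R^m$. Probability measures carry the weak topology, metrized by the bounded Lipschitz distance, and $\mathcal W_2$ is the Wasserstein distance.

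\section{The multivariate model setup}\label{s:setup}

Fix $m\ge1$ and $\alpha>0$, and let $d=d(n)$ satisfy $n/d\to\alpha$. Let $G\in\R^{n\times d}$ have independent standard Gaussian entries and rows $g_1,\dots,g_n$. For $W\in\R^{d\times m}$, put
$$\hat\nu_n=\frac1n\sum_{i=1}^n\delta_{W^\top g_i}.$$

\begin{definition}\label{def:stable}
A \emph{stable algorithm} is a sequence of measurable maps $W=W_n(G,\omega)\in\R^{d\times m}$, locally Lipschitz in $G$, where $\omega$ is a random seed independent of $G$, such that
$$W^\top W\to I\ \text{ in probability}\qquad\text{and}\qquad \E\|D_GW\|^2\to0 .$$
It \emph{realizes} $\nu$ if $\hat\nu_n\to\nu$ in probability.
\end{definition}

Here $\|D_GW\|$ is the operator norm between the two Frobenius spaces. Algorithms with a dimension-free Lipschitz constant are those with $\|D_GW\|=O(n^{-1/2})$. Replacing $W$ by the orthonormal frame $W(W^\top W)^{-1/2}$ does not change the realized law.

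We next define the laws that will appear. A \emph{clock} is a nondecreasing map $Q:[0,1]\to\cS^m_{\ge0}$ with $\tr Q_s=ms$ and $Q_1=I$. The set $\cQ$ of clocks is compact for uniform convergence. For $m=1$, the only clock is $Q_s=s$.

\begin{definition}\label{def:adm}
For $Q\in\cQ$, let $\cN(Q)$ be the set of laws of $Z_1+A$, where, for some filtration $(\cG_s)_{s\in[0,1]}$,
\begin{itemize}
\item $Z$ is adapted, $Z_0=0$, and $Z_t-Z_s\sim N(0,Q_t-Q_s)$ is independent of $\cG_s$ for $s\le t$;
\item $A$ is a square integrable, $\cG_1$-measurable vector of $\R^m$ such that
\begin{equation}\label{eq:adm}
\alpha\,\E A^{\otimes2}\preceq I\qquad\text{and}\qquad\alpha\,\E\big(A-\E[A\mid\cG_s]\big)^{\otimes2}\preceq I-Q_s\quad\text{for all }s\in[0,1].
\end{equation}
\end{itemize}
We set $\cN=\bigcup_{Q\in\cQ}\cN(Q)$.
\end{definition}

The proofs use a discrete version. A \emph{grid} is a sequence $q=(q_0,\dots,q_N)$ of matrices with $0=q_0\preceq\dots\preceq q_N$. We write $\Delta q_j=q_j-q_{j-1}$, and $Q[N]$ for the grid $(Q_{j/N})_{0\le j\le N}$.

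\begin{definition}\label{def:scheme}
A \emph{$q$-scheme} is a family $(Z_j,M_j)_{0\le j\le N}$ of square integrable vectors of $\R^m$, with $Z_0=M_0=0$, such that $\zeta_j=Z_j-Z_{j-1}\sim N(0,\Delta q_j)$ is independent of $(Z_l,M_l)_{l<j}$. It is \emph{feasible} if
\begin{equation}\label{eq:feas}
\alpha\,\E(M_N-M_j)^{\otimes2}\preceq q_N-q_j\qquad\text{for }0\le j<N .
\end{equation}
The set of laws of $Z_N+M_N$ over feasible $q$-schemes is denoted by $\cN(q)$.
\end{definition}

We speak of a \emph{martingale scheme} if $\eta_j=M_j-M_{j-1}$ has zero mean given $(Z_l,M_l)_{l<j}$ for every $j\ge2$. Nothing is required of $\eta_1$. Replacing $M_j$, for $j\ge1$, by $\E[M_N\mid (Z_l,M_l)_{l\le j}]$ turns a feasible scheme into a feasible martingale scheme with the same $Z_N+M_N$.

\section{Preliminary results}\label{s:prelim}

For $C,K\in\cS^m_{\ge0}$, $f\in\BL$ and a standard Gaussian vector $\zeta$, define
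$$\sH_Cf(y)=\E f(y+C^{1/2}\zeta),\qquad \sS_Kf(y)=\sup_{u\in\R^m}\Big\{f(y+Ku)-\tfrac12u^\top Ku\Big\}.$$
Both operators are monotone and commute with translations and with the addition of constants. Hence they map $\BL$ to itself, do not increase Lipschitz constants, and are contractions for the uniform norm. For $K\succ0$ we have $\sS_Kf(y)=\sup_x\{f(x)-\frac12|x-y|_K^2\}$.

Fix $h\in\BL$ and a grid $q$. Let $\mathcal K_N$ be the set of sequences $K_0\succeq\dots\succeq K_{N-1}\succ0$, and put $K_N=0$. For $K\in\mathcal K_N$, define $E_N=\Gamma_N=h$ and, for $j=N,\dots,1$,
\begin{align}
\phi_j&=\sS_{K_{j-1}-K_j}E_j,\qquad E_{j-1}=\sH_{\Delta q_j}\phi_j,\label{eq:E}\\
\Gamma_{j-1}(\xi)&=\min_{z\in\R^m}\Big\{E_{j-1}(z)+\tfrac12|\xi-z|^2_{K_{j-1}}\Big\}.\label{eq:Gamma}
\end{align}
Let $\chi_{j-1}(\xi)$ be the minimizer in \eqref{eq:Gamma} closest to $\xi$. The \emph{Parisi functional} is
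\begin{equation}\label{eq:P}
\cP(q,K;h)=E_0(0)+\frac1{2\alpha}\sum_{j=1}^N\tr\big(K_{j-1}^{-1}\Delta q_j\big).
\end{equation}

\begin{lemma}\label{lem:inf}
The function minimized in \eqref{eq:Gamma} is convex in $z$, the maps $\chi_j$ are well defined, and $\phi_j=\sS_{K_{j-1}}\Gamma_j$ for $1\le j\le N$. Every martingale $q$-scheme satisfies
\begin{equation}\label{eq:lagr}
\E h(Z_N+M_N)-\frac12\sum_{j=1}^N\E|\eta_j|^2_{K_{j-1}}\le E_0(0).
\end{equation}
If all the $\Delta q_j$ are positive definite, some martingale $q$-scheme achieves equality.
\end{lemma}

\begin{remark}
(i) Formally, as the grid is refined, $E$ and $\Gamma$ solve
$$\partial_sE+\tfrac12\tr(\dot Q\,D^2E)-\tfrac12DE^\top\dot K\,DE=0,\qquad \partial_s\Gamma+\tfrac12\tr\big(\dot Q\,D^2\Gamma\,(I-KD^2\Gamma)^{-1}\big)=0 .$$
We use neither equation. For $Q_s=s\sigma^2$ and $K_s=\gamma(T-s)\sigma^2$, the functions $E$ and $\chi$ are those of \cite{BE}. The vector $DE(\chi)$ is then the price, and $\xi=Z+M$ plays the role of their state process. A similar transformation appears for the Schr\"odinger--Bass bridge \cite{AHL}.

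(ii) The choice $K_s=C+\int_s^1\mu\,dQ$ with a scalar function $\mu$ formally gives the functional that the replica method predicts for the true maximum in \eqref{eq:opt}, where $\mu$ is required to be nondecreasing \cite[Section 2]{MZ24}. Here $K$ is an arbitrary nonincreasing matrix path.
\end{remark}

The next lemma lets us pass to the limit in schemes.

\begin{lemma}\label{lem:comp}
(i) Fix $N$. If $q^k\to q$ and $\nu_k\in\cN(q^k)$, then $(\nu_k)$ is tight and its limit points are in $\cN(q)$.

(ii) Let $Q^k\to Q$ in $\cQ$, let $N_k\to\infty$ be powers of two, and let $\nu_k\in\cN(Q^k[N_k])$. Then $(\nu_k)$ is tight and its limit points are in $\cN(Q)$.

(iii) We have $\cN(Q)=\bigcap_N\cN(Q[N])$. The sets $\cN(Q)$ are convex and compact, and $\cN$ is compact.
\end{lemma}

These two lemmas give the following duality. It is in the spirit of the martingale form of Parisi's formula in \cite{Mou}.

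\begin{theorem}\label{thm:dual}
For every $Q\in\cQ$ and $h\in\BL$,
$$\max_{\nu\in\cN(Q)}\int h\,d\nu=\cP(Q;h):=\inf_{N\ge1}\ \inf_{K\in\mathcal K_N}\cP(Q[N],K;h).$$
\end{theorem}

\section{Main result}\label{s:main}

\begin{theorem}\label{thm:main}
For every $m\ge1$ and $\alpha>0$, the set of laws realized by stable algorithms is $\cN$. More precisely:

(i) For every stable algorithm, the distance from $\hat\nu_n$ to $\cN$ tends to zero in probability.

(ii) Let $\nu\in\cN$ and $N\ge1$. There is an AMP algorithm that uses $2N+1$ multiplications by $G$ or $G^\top$, satisfies $\E\|D_GW\|^2=O(1/n)$, and realizes a law $\nu_N$ with $\mathcal W_2(\nu_N,\nu)\le C(m,\alpha)N^{-1/2}$. Letting $N$ grow slowly with $n$ gives a stable algorithm that realizes $\nu$.
\end{theorem}

\begin{proof}
Part (i) is proved in Subsection \ref{ss:upper} and part (ii) in Subsection \ref{ss:amp}.
\end{proof}

\begin{theorem}\label{thm:parisi}
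For $h\in\BL$, let
\begin{equation}\label{eq:ALG}
\ALG(h)=\max_{Q\in\cQ}\ \inf_{N\ge1}\ \inf_{K\in\mathcal K_N}\cP(Q[N],K;h).
\end{equation}
For every stable algorithm and every $\e>0$, we have $\frac1n\sum_ih(W^\top g_i)\le\ALG(h)+\e$ with probability tending to one. For some stable algorithm, $\frac1n\sum_ih(W^\top g_i)\to\ALG(h)$ in probability. Moreover, a law $\nu$ is realized by a stable algorithm if and only if there is a clock $Q$ such that $\int f\,d\nu\le\cP(Q;f)$ for all $f\in\BL$.
\end{theorem}

\begin{proof}
Since $\cN$ is compact, Theorem \ref{thm:dual} shows that the maximum in \eqref{eq:ALG} is attained and equals $\max_{\nu\in\cN}\int h\,d\nu$. The first two claims then follow from Theorem \ref{thm:main}. The last one follows from Theorems \ref{thm:dual} and \ref{thm:main} and the Hahn--Banach theorem, because $\cN(Q)$ is convex and compact.
\end{proof}

\section{Properties of the threshold and examples}\label{s:ex}

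\subsection{Transport properties}
Put $r=\alpha^{-1/2}$. The first constraint in \eqref{eq:adm} gives $\mathcal W_2(\nu,N(0,I))\le r\sqrt m$ for $\nu\in\cN$. It also shows that $\E[(\theta^\top(Z_1+A))^2]^{1/2}$ lies in $[1-r,1+r]$ for every unit vector $\theta$.

Conversely, let $Z$ be a standard Brownian motion and let $A=F(Z_1)$, where $F$ is $r$-Lipschitz and $\E A=0$. The Gaussian Poincar\'e inequality gives \eqref{eq:adm} with $Q_s=sI$. Taking $F$ linear, we find
$$N(0,\Sigma)\in\cN\iff(1-r)_+^2\,I\preceq\Sigma\preceq(1+r)^2I,\qquad\qquad\max_{\nu\in\cN}\mathcal W_2\big(\nu,N(0,I)\big)=\sqrt{m/\alpha}.$$
For the set of all feasible projections, \cite{MZ22} finds this radius exactly for $m=1$, and up to logarithmic factors for general $m$.

The same criterion applies beyond Gaussian laws. Caffarelli's theorem \cite{Ca} states that the Brenier map from $e^{-U}$ to $e^{-V}$ is $\sqrt{b/a}$-Lipschitz when $D^2U\preceq bI$ and $D^2V\succeq aI$. Let $\alpha>1$, and let $\nu=e^{-V}$ be centered with $(1+r)^{-2}I\preceq D^2V\preceq(1-r)^{-2}I$. Applying the theorem to the Brenier map $T$ from $N(0,I)$ to $\nu$ and to its inverse gives $(1-r)I\preceq DT\preceq(1+r)I$. Thus $T-\mathrm{id}$ is $r$-Lipschitz and $\nu\in\cN$. The Gaussian case shows that both constants are sharp.

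\subsection{One direction and the negative perceptron}
Let $m=1$. There is only one clock, so the set of realized laws is convex. Let $\mathcal L$ be the set of functions $\mu:[0,1)\to[0,\infty)$ that are constant on the cells of some uniform partition. For $\mu\in\mathcal L$ and $c>0$, let $f_\mu$ be the Cole--Hopf solution of
\begin{equation}\label{eq:pde}
\partial_sf+\tfrac12\partial_{xx}f+\tfrac12\mu(s)(\partial_xf)^2=0,\qquad f(1,x)=\sup_{u\in\R}\Big\{h(x+u)-\frac{u^2}{2c}\Big\},
\end{equation}
and set
$$\sF(\mu,c)=f_\mu(0,0)+\frac1{2\alpha}\int_0^1\frac{ds}{c+\int_s^1\mu}.$$
The replica prediction for the true maximum is the infimum of $\sF$ over nondecreasing $\mu$ \cite[Section 2]{MZ24}.

\begin{corollary}\label{cor:one}
For $m=1$ and $h\in\BL$, we have $\ALG(h)=\inf_{\mu\in\mathcal L,\,c>0}\sF(\mu,c)$.
\end{corollary}

\begin{proof}
On an interval of length $\tau$ where $\mu=a$, equation \eqref{eq:pde} is solved by $\sT_{a,\tau}f=a^{-1}\log\sH_\tau e^{af}$, with $\sT_{0,\tau}=\sH_\tau$. For $a>0$, the Gibbs variational principle reads
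$$\sT_{a,\tau}f(y)=\sup_\rho\Big\{\int f(y+x)\rho(dx)-\frac1a\mathrm{Ent}\big(\rho\,|\,N(0,\tau)\big)\Big\}.$$
Restricting $\rho$ to translates of $N(0,\tau)$ gives the first inequality below. Talagrand's inequality $\mathcal W_2^2(\rho,N(0,\tau))\le2\tau\,\mathrm{Ent}(\rho\,|\,N(0,\tau))$ \cite{Ta} gives the second:
\begin{equation}\label{eq:sandwich}
\sS_{a\tau}\sH_\tau f\le\sT_{a,\tau}f\le\sH_\tau\sS_{a\tau}f .
\end{equation}

Given $(\mu,c)$, take $N$ such that $\mu$ is constant on the cells of length $1/N$, and put $K_{j-1}=c+\int_{j/N}^1\mu$ for $1\le j\le N$. The first inequality in \eqref{eq:sandwich}, together with $\sS_kf\ge f$, gives $f_\mu(0,0)\ge E_0(0)$. As $N\to\infty$, the sum in \eqref{eq:P} tends to the integral in $\sF$. Hence $\sF(\mu,c)\ge\ALG(h)$.

Given $K\in\mathcal K_N$, put $c=K_{N-1}$ and $\tau=1/(NL)$ with $L$ an integer. Let $\mu=(K_{j-1}-K_j)/\tau$ on $[j/N-\tau,j/N)$ for $1\le j<N$, and $\mu=0$ elsewhere. The second inequality in \eqref{eq:sandwich} gives $f_\mu(0,0)\le E_0(0)$. As $L\to\infty$, the integral in $\sF$ tends to the sum in \eqref{eq:P}. Hence $\inf\sF\le\ALG(h)$.
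\end{proof}

Say that the margin $\kappa\in\R$ is \emph{stably solvable} at density $\alpha$ if some stable algorithm satisfies $\frac1n\#\{i:W^\top g_i<\kappa-\e\}\to0$ in probability for every $\e>0$. Let $f^\kappa_\mu$ be the Cole--Hopf solution of the equation in \eqref{eq:pde} with final condition $-\frac12(\kappa-x)_+^2$.

\begin{corollary}\label{cor:perc}
The margin $\kappa$ is stably solvable if and only if
$$\alpha\le\inf_{\mu\in\mathcal L}\ \frac{1}{-2f^\kappa_\mu(0,0)}\int_0^1\frac{ds}{1+\int_s^1\mu}.$$
\end{corollary}

\begin{proof}
Let $h_L(x)=-L\min\{(\kappa-x)_+,1\}\le0$. By Theorem \ref{thm:parisi}, $\kappa$ is stably solvable if and only if $\ALG(h_L)\ge0$ for all $L>0$. By Corollary \ref{cor:one}, this means that $\sF(c\mu,c)\ge0$ for all $L$, $\mu$ and $c$. As $L\to\infty$, the final condition in \eqref{eq:pde} decreases to $-(\kappa-x)_+^2/(2c)$. By monotone convergence and scaling, $c\,\sF(c\mu,c)$ then decreases to $f_\mu^\kappa(0,0)+\frac1{2\alpha}\int_0^1(1+\int_s^1\mu)^{-1}ds$. Since $f^\kappa_\mu(0,0)<0$, the claim follows.
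\end{proof}

The choice $\mu=0$ gives Gardner's value $1/\E(\kappa-Z_1)_+^2$. For $\kappa\ge0$ it is optimal. Indeed, $\mathbb P(Z_1<\kappa)\le\E(\kappa-Z_1)_+^2$ in that case, so $A=(\kappa-Z_1)_+$ satisfies \eqref{eq:adm} at this density by the Poincar\'e inequality. For $\kappa<0$, the corollary gives the threshold without any assumption on replica symmetry breaking.

\section{Proofs}\label{s:proofs}

\subsection{Proofs of the results of Section \ref{s:prelim}}

\begin{proof}[Proof of Lemma \ref{lem:inf}]
We first check that $\sS_K\sS_{K'}=\sS_{K+K'}$ for $K,K'\in\cS^m_{\ge0}$. The left side is a supremum over pairs $(u,u')$, and taking $u=u'$ gives one inequality. For the other, write $Ku+K'u'=(K+K')v$ and note that
$$u^\top Ku+u'^\top K'u'-v^\top(K+K')v=(u-v)^\top K(u-v)+(u'-v)^\top K'(u'-v)\ge0 .$$

We now prove $E_j=\sS_{K_j}\Gamma_j$ by backward induction. This is clear for $j=N$. Suppose it holds for $j$, and write $K=K_{j-1}$ in this paragraph. Then $\phi_j=\sS_K\Gamma_j$, that is,
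\begin{equation}\label{eq:phi}
\phi_j(y)=\sup_x\Big\{\Gamma_j(x)-\tfrac12|x-y|^2_{K_{j-1}}\Big\}.
\end{equation}
So $\phi_j+\frac12|\cdot|_K^2$ is a supremum of affine functions. Averaging over translations shows that $\psi=E_{j-1}+\frac12|\cdot|_K^2$ is convex. Since $E_{j-1}$ is bounded, the minimizers in \eqref{eq:Gamma} form a nonempty compact convex set at bounded distance from $\xi$. Thus $\chi_{j-1}$ is well defined and Borel, and $\Gamma_{j-1}\in\BL$. Finally, $\Gamma_{j-1}(\xi)=\frac12|\xi|_K^2-\psi^*(K^{-1}\xi)$, where $\psi^*$ is the convex conjugate. Therefore $\sS_K\Gamma_{j-1}=\psi^{**}-\frac12|\cdot|_K^2=E_{j-1}$, which completes the induction.

Take a martingale scheme. Put $\xi_j=Z_j+M_j$, $y_0=0$, and $y_j=\chi_j(\xi_j)$ for $1\le j<N$. By \eqref{eq:phi},
\begin{equation}\label{eq:step}
\Gamma_j(\xi_j)\le\phi_j(y_{j-1}+\zeta_j)+\tfrac12|\xi_{j-1}-y_{j-1}+\eta_j|^2_{K_{j-1}}.
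\end{equation}
The first term on the right has mean $\E E_{j-1}(y_{j-1})$. In the second, the cross term has mean zero: for $j\ge2$ by the martingale property, and for $j=1$ because $\xi_0=y_0$. Hence
$$\E\Gamma_1(\xi_1)\le E_0(0)+\tfrac12\E|\eta_1|^2_{K_0},\qquad\E\Gamma_j(\xi_j)\le\E\Gamma_{j-1}(\xi_{j-1})+\tfrac12\E|\eta_j|^2_{K_{j-1}}\quad(j\ge2).$$
Summing gives \eqref{eq:lagr}.

Now let all the $\Delta q_j$ be positive definite, and let $\zeta_j\sim N(0,\Delta q_j)$ be independent. The supremum in \eqref{eq:phi} is attained. If $\phi_j$ is differentiable at $y$, a maximizer $x$ satisfies $D\phi_j(y)=K_{j-1}^{-1}(x-y)$. Since $\phi_j$ is Lipschitz and $\zeta_j$ has a density, we can define recursively, with $\xi_0=0$ and $y_j$ as above,
$$\xi_j=y_{j-1}+\zeta_j+K_{j-1}D\phi_j(y_{j-1}+\zeta_j),\qquad M_j=\xi_j-Z_j .$$
Then \eqref{eq:step} is an equality. The function $E_{j-1}$ is smooth, with $DE_{j-1}=\sH_{\Delta q_j}D\phi_j$. For $j\ge2$, the first order condition in \eqref{eq:Gamma} is
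$$\xi_{j-1}=y_{j-1}+K_{j-1}DE_{j-1}(y_{j-1}).$$
Consequently $\eta_j=K_{j-1}\big(D\phi_j(y_{j-1}+\zeta_j)-DE_{j-1}(y_{j-1})\big)$ is bounded and has conditional mean zero. We have built a martingale scheme with equality in \eqref{eq:lagr}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:comp}]
(i) By \eqref{eq:feas}, the corresponding schemes are bounded in $L^2$, so they converge in law along a subsequence. The laws of the $\zeta_j$ and their independence from the past pass to the limit. So does \eqref{eq:feas}, by Fatou's lemma applied to $(\theta^\top(M_N-M_j))^2$ for each $\theta\in\R^m$.

(ii) Index the $k$th scheme by the times $j/N_k$. The argument of (i) and a diagonal extraction give a limit $(Z_s,M_s)$ indexed by the dyadic $s\in[0,1]$. It satisfies $\alpha\E(M_1-M_s)^{\otimes2}\preceq I-Q_s$, and $Z_t-Z_s\sim N(0,Q_t-Q_s)$ is independent of $(Z_u,M_u)_{u\le s}$. Let $A=M_1$. For $s\in[0,1]$, let $\cG_s$ be the completed $\sigma$-field generated by the $(Z_u,M_u)$ with $u\le s$ dyadic, and extend $Z$ by continuity in $L^2$. Approximating $s$ from above gives the independence of the increments. Approximating $s$ from below gives \eqref{eq:adm}, because the conditional expectation is the best predictor and $M_0=0$.

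(iii) Sampling $Z$ and $\E[A\mid\cG_s]$ at the times $j/N$, $j\ge1$, shows that $\cN(Q)\subset\cN(Q[N])$. The equality and the compactness statements then follow from (ii) and the compactness of $\cQ$. Choosing between two $q$-schemes with an independent coin gives a $q$-scheme. So each $\cN(q)$ is convex, and hence so is $\cN(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
By Lemma \ref{lem:comp}, $\max_{\cN(Q)}\int h\,d\nu=\inf_N\max_{\cN(Q[N])}\int h\,d\nu$. It is therefore enough to prove, for every grid $q$, that
\begin{equation}\label{eq:gridual}
v(q):=\max_{\nu\in\cN(q)}\int h\,d\nu=\inf_{K\in\mathcal K_N}\cP(q,K;h).
\end{equation}
For a scheme, let $U_j=\E(M_N-M_j)^{\otimes2}$. For $K\in\mathcal K_N$, let $\Lambda_0=K_0^{-1}$ and $\Lambda_j=K_j^{-1}-K_{j-1}^{-1}\succeq0$. In a martingale scheme the $\eta_j$ are orthogonal, so $U_j=\sum_{l>j}\E\eta_l^{\otimes2}$. Summation by parts gives
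\begin{equation}\label{eq:parts}
\sum_{j=1}^N\Big(\E|\eta_j|^2_{K_{j-1}}-\frac1\alpha\tr(K_{j-1}^{-1}\Delta q_j)\Big)=\sum_{j=0}^{N-1}\tr\Big(\Lambda_j\Big(U_j-\frac{q_N-q_j}\alpha\Big)\Big).
\end{equation}
The right side is nonpositive for a feasible scheme. With \eqref{eq:lagr}, this proves $v(q)\le\cP(q,K;h)$.

For the converse, suppose first that all the $\Delta q_j$ are positive definite. The set of vectors $(\E h(Z_N+M_N),U_0,\dots,U_{N-1})$ over all $q$-schemes is convex, and $M=0$ is strictly feasible. By the Lagrange multiplier theorem in finite dimension, there are $\lambda_0,\dots,\lambda_{N-1}\in\cS^m_{\ge0}$ such that every $q$-scheme satisfies
$$\E h(Z_N+M_N)-\frac12\sum_{j=0}^{N-1}\tr\Big(\lambda_j\Big(U_j-\frac{q_N-q_j}\alpha\Big)\Big)\le v(q).$$
Let $K_j=(\e I+\lambda_0+\dots+\lambda_j)^{-1}$, and apply this inequality to the scheme that achieves equality in \eqref{eq:lagr}. By \eqref{eq:parts} and $U_0\succeq0$, we get $\cP(q,K;h)\le v(q)+\e\tr(q_N)/(2\alpha)$. Letting $\e\to0$ proves \eqref{eq:gridual} in this case.

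For a general grid, let $q^\e_j=q_j+\e jI$. This increases the sum in \eqref{eq:P}, and changes $E_0(0)$ by at most $N\sqrt{m\e}\,\mathrm{Lip}(h)$, uniformly in $K$. Hence $\inf_K\cP(q,K;h)\le v(q^\e)+N\sqrt{m\e}\,\mathrm{Lip}(h)$. By Lemma \ref{lem:comp}(i), $\limsup_{\e\to0}v(q^\e)\le v(q)$.
\end{proof}

\subsection{Limits of stable algorithms}\label{ss:upper}

We prove Theorem \ref{thm:main}(i). Let $g$ be a standard Gaussian vector of $\R^p$. For $F:\R^p\to\R$ and $V:\R^p\to\R^p$ in the Gaussian Sobolev space, we use the Poincar\'e inequality $\mathrm{Var}\,F\le\E|DF|^2$, its $L^1$ form $\E|F-\E F|\le\sqrt{\pi/2}\,\E|DF|$ \cite{Pi}, and the divergence bound \cite[Section 1.3]{Nu}
\begin{equation}\label{eq:div}
\E\big(g^\top V-\operatorname{div}V\big)^2\le\E|V|^2+\E|DV|^2 .
\end{equation}

\emph{Step 1: reductions.} Projecting $W$ onto the ball $\{|W|\le2\sqrt m\}$ preserves stability and changes $W$ with probability $o(1)$. So we may assume that $W$ takes values in this ball. Suppose that, along a subsequence, $\hat\nu_n$ is at distance more than $\e$ from $\cN$ with probability more than $\e$. By Markov's inequality, we can freeze the seed so that this probability stays above $\e/2$, while
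$$\lambda^2:=\E\|DW\|^2\to0\qquad\text{and}\qquad\E W^\top W\to I .$$
The rank of $DW$ is at most $dm$, so $\E|DW|^2\le dm\lambda^2$.

Since $\E\|G\|^2=O(n)$, the measures $\E\hat\nu_n$ have bounded second moments. Along a further subsequence they converge to some $\nu$. For $h\in\BL$, the gradient of $G\mapsto\int h\,d\hat\nu_n$ has norm at most $\mathrm{Lip}(h)\,n^{-1/2}(|W|+\|G\|\,\|DW\|)$, whose mean tends to zero. Hence $\hat\nu_n\to\nu$ in probability. To reach a contradiction, it suffices to show that $\nu\in\cN$.

\emph{Step 2: the clock.} Let $(G_t)_{t\in[0,1]}$ be a matrix Brownian motion with $G_1=G$, rows $g_{t,i}$ and filtration $(\cF_t)$. Put $W_t=\E[W\mid\cF_t]$ and $R_t=\E W_t^\top W_t$. Let $W=\sum_{k\ge0}W^{[k]}$ be the expansion of $W$ in Hermite polynomials of $G$, grouped by degree. Conditioning on $\cF_t$ keeps different degrees orthogonal and multiplies second moments in degree $k$ by $t^k$. Thus
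$$R_t=\sum_{k\ge0}t^k\,\E\big[W^{[k]\top}W^{[k]}\big].$$
The map $t\mapsto t\tr R_t/\tr R_1$ is an increasing bijection of $[0,1]$. Let $t_n(\cdot)$ be its inverse, and let $Q^n_s$ be the value of $tR_t$ at $t=t_n(s)$. Then $Q^n$ is nondecreasing, $\tr Q^n_s=s\tr R_1$, and $Q^n_1\to I$. Along a subsequence, $Q^n$ converges uniformly to a clock $Q$.

\emph{Step 3: the divergence term.} Define $A_i\in\R^m$ by $(A_i)_b=\sum_{l=1}^d\partial W_{lb}/\partial G_{il}$. Fix a unit vector $\theta\in\R^m$, and put $w=W\theta\in\R^d$ and $a=(\theta^\top A_i)_{i\le n}\in\R^n$. The component $w^{[k]}$ contributes to $a$ a term $a^k$ of degree $k-1$. Writing $\partial_{il}=\partial/\partial G_{il}$ and integrating by parts,
$$\E|a^k|^2=\sum_{l=1}^d\E\Big[w^{[k]}_l\sum_{i=1}^n\big(G_{il}a^k_i-\partial_{il}a^k_i\big)\Big].$$
Apply \eqref{eq:div} in the $l$th column of $G$ and sum over $l$. The second moments of the inner sums add up to at most $d\,\E|a^k|^2+\E|Da^k|^2=(d+k-1)\E|a^k|^2$. By the Cauchy--Schwarz inequality,
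$$\E|a^k|^2\le(d+k)\,\E|w^{[k]}|^2 .$$
Also $\sum_kk\,\E|w^{[k]}|^2=\E|Dw|^2\le d\lambda^2$. Since $1-t^{k-1}\le1-t^{k+1}$, we obtain, for $t\in(0,1]$,
\begin{equation}\label{eq:budget}
\begin{aligned}
\E|a|^2&\le d\,\big(\theta^\top R_1\theta+\lambda^2\big),\\
\E\big|a-\E[a\mid\cF_t]\big|^2=\sum_{k\ge1}(1-t^{k-1})\,\E|a^k|^2&\le d\,\big(\theta^\top(R_1-tR_t)\theta+\lambda^2\big).
\end{aligned}
\end{equation}

\emph{Step 4: the cavity field.} Let $W^i$ be the conditional expectation of $W$ given the rows of $G$ other than $g_i$. Then $W^i_t=\E[W^i\mid\cF_t]$ depends only on the other rows of $G_t$. Define $Z_{t,i}=(W_t^i)^\top g_{t,i}$. By the Poincar\'e inequality in $g_i$ and Jensen's inequality,
\begin{equation}\label{eq:loo}
\frac1n\sum_i\E|W_t-W^i_t|^2\le\frac1n\sum_i\E|D_{g_i}W|^2=\frac1n\E|DW|^2=O(\lambda^2).
\end{equation}
Each coordinate of $W^\top g_i-Z_{1,i}-A_i$ has the form $g_i^\top V-\operatorname{div}_{g_i}V$, where $V$ is a column of $W-W^i$. So \eqref{eq:div} and \eqref{eq:loo} give
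\begin{equation}\label{eq:split}
\frac1n\sum_i\E\big|W^\top g_i-Z_{1,i}-A_i\big|^2=O(\lambda^2).
\end{equation}

Fix $\theta\in\R^m$ and times $s<t$, which may depend on $n$. Put $Y_i=\theta^\top(Z_{t,i}-Z_{s,i})$ and $v=\theta^\top(tR_t-sR_s)\theta$. We claim that
\begin{equation}\label{eq:cf}
\frac1n\sum_i\E\Big|\E\big[e^{\mathrm iY_i}\mid\cF_s\big]-e^{-v/2}\Big|^2\to0 .
\end{equation}
With $w_t^i=W_t^i\theta$, we have $Y_i=(w^i_t-w^i_s)^\top g_{s,i}+(w^i_t)^\top(g_{t,i}-g_{s,i})$. Let primes refer to a second Brownian motion that agrees with the first up to time $s$ and continues independently. Given the other rows of both motions, $Y_i$ and $Y_i-Y_i'$ are centered Gaussian variables with respective variances
$$s|w^i_t-w^i_s|^2+(t-s)|w_t^i|^2\qquad\text{and}\qquad s|w^i_t-w'^i_t|^2+(t-s)\big(|w^i_t|^2+|w'^i_t|^2\big).$$
All these vectors are bounded. By \eqref{eq:loo}, deleting the superscript $i$ changes the two variances by $O(\lambda)$ in $L^1$, on average over $i$. After the deletion, their means are $v$ and $2v$.

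Now view $w_s$, $w_t$ and $w'_t$ as functions of the normalized increments of the two motions. Their differentials are conditional expectations of $Dw$, composed with contractions, so their operator norms are $O(\lambda)$ in $L^2$. By the Poincar\'e inequality, the two variances are within $O(\lambda)$ of $v$ and $2v$. The $i$th term of \eqref{eq:cf} equals
$$\E e^{\mathrm i(Y_i-Y_i')}-2e^{-v/2}\,\E e^{\mathrm iY_i}+e^{-v},$$
and the claim follows.

\emph{Step 5: conclusion.} Fix $N$ and let $t_j=t_n(j/N)$. Let $\iota$ be uniform on $\{1,\dots,n\}$ and independent of the Brownian motion. Put $Z_j=Z_{t_j,\iota}$, $M_0=0$, and $M_j=\E[A_\iota\mid\cF_{t_j},\iota]$ for $j\ge1$. These vectors are bounded in $L^2$, so they converge in law along a subsequence.

The vectors $(Z_l,M_l)_{l<j}$ are measurable with respect to $\cF_{t_{j-1}}$ and $\iota$. Hence \eqref{eq:cf} shows that the limit is a $Q[N]$-scheme. Dividing \eqref{eq:budget} by $n$ and using Fatou's lemma shows that it is feasible. By \eqref{eq:split}, its terminal law is $\nu$. Thus $\nu\in\cN(Q[N])$ for every $N$, and $\nu\in\cN(Q)$ by Lemma \ref{lem:comp}(iii). \qed

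\subsection{The algorithm}\label{ss:amp}

We prove Theorem \ref{thm:main}(ii). Let $\nu\in\cN(Q)$, $q=Q[N]$ and $\e=2m/N$, so that $\Delta q_j\preceq\frac\e2I$. Take a feasible $q$-scheme with terminal law $\nu$.

\emph{Step 1: Lipschitz controls.} Let $\omega_j,\omega_j'$ be standard Gaussian vectors of $\R^m$, independent of each other and of the $\zeta_j$. Drawing the $M_j$ one after the other from their conditional laws, we may assume that $M_j$ is a function of $(\zeta_l,\omega_l)_{l\le j}$. Approximate $M_N$ in $L^2$ by a bounded Lipschitz function $\tilde M_N$ of these variables. Let $\tilde M_0=0$ and $\tilde M_j=\E[\tilde M_N\mid(\zeta_l,\omega_l)_{l\le j}]$ for $j\ge1$. For $\delta>0$, redefine
$$\eta_j=\tilde M_j-\tilde M_{j-1}+\delta\omega'_j,\qquad B_j=\alpha\,\E\eta_j^{\otimes2}\succ0\qquad(1\le j\le N).$$
Each $\eta_j$ is a Lipschitz function of $(\zeta_l,\omega_l,\omega'_l)_{l\le j}$, and $\E\eta_l\eta_j^\top=0$ for $l\ne j$. By \eqref{eq:feas} at the index $j-1$, if the approximation is close enough and $\delta$ is small enough, then
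$$\E\Big|\sum_j\eta_j-M_N\Big|^2\le\e\qquad\text{and}\qquad\sum_{l\ge j}B_l\prec(1+\e)I-q_j\quad(1\le j\le N).$$
Put $B_0=(1+\e)I-\sum_{l\ge1}B_l\succ0$. The last inequality says that $C_j:=\sum_{l<j}B_l-q_j\succeq0$. We also set $C_0=0$.

\emph{Step 2: producing the noise.} The algorithm will generate independent vectors $\bar z_j\sim N(0,B_j)$, $0\le j\le N$, and must compute $\zeta_j$ from $\bar z_0,\dots,\bar z_{j-1}$. Let $\rho_0=0$. Suppose that $\zeta_1,\dots,\zeta_{j-1}$ and $\rho_{j-1}\sim N(0,C_{j-1})$ are independent and do not depend on $\bar z_{j-1},\dots,\bar z_N$. The vector $\rho_{j-1}+\bar z_{j-1}$ has covariance $C_{j-1}+B_{j-1}=\Delta q_j+C_j$. So we can split it as
$$\rho_{j-1}+\bar z_{j-1}=\zeta_j+\rho_j,$$
with $\zeta_j\sim N(0,\Delta q_j)$ and $\rho_j\sim N(0,C_j)$ independent, by a linear map that uses one fresh standard Gaussian vector. Collect these fresh vectors and the $\omega_j,\omega'_j$ in one Gaussian vector $\sigma$. Then
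\begin{equation}\label{eq:rem}
\eta_j=f_j(\bar z_0,\dots,\bar z_{j-1},\sigma)\ \text{ with $f_j$ Lipschitz},\qquad\sum_{j=0}^N\bar z_j-Z_N=\rho_N+\bar z_N\sim N(0,\e I).
\end{equation}

\emph{Step 3: the iteration.} The seed consists of $n$ independent copies of $\sigma$, one for each row, and of a matrix $w_0\in\R^{d\times m}$ with independent $N(0,B_0/d)$ rows. Let $u_0=0$, $z_0=Gw_0$ and $b_{lj}=\alpha B_l^{-1}\E[\bar z_l\eta_j^\top]$. For $1\le j\le N$, applying $f_j$ row by row, set
\begin{equation}\label{eq:amp}
u_j=f_j(z_0,\dots,z_{j-1},\sigma),\qquad w_j=\frac1dG^\top u_j-\sum_{l<j}w_lb_{lj},\qquad z_j=Gw_j-u_j .
\end{equation}
The output is $W=(1+\e)^{-1/2}\sum_{j=0}^Nw_j$.

Let $\Xi=1+|w_0|+n^{-1/2}(\|G\|+|\sigma|)$, where $|\sigma|$ is the norm of all $n$ copies. All moments of $\Xi$ are bounded in $n$. Induction in \eqref{eq:amp} shows that
$$|w_j|+n^{-1/2}\big(|u_j|+|z_j|\big)+n^{1/2}\|D_Gw_j\|+\|D_Gu_j\|+\|D_Gz_j\|$$
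is bounded by a polynomial in $\Xi$ that does not depend on $n$. Hence $\E\|D_GW\|^2=O(1/n)$.

\emph{Step 4: state evolution.} We follow the conditioning method of \cite{Bo,BM}. All limits are in probability. We claim that
\begin{equation}\label{eq:se}
w_l^\top w_j\to\mathbf 1_{l=j}B_j\qquad\text{and}\qquad|z_j-\bar z_j|=o(\sqrt n),
\end{equation}
where $\bar z_j$ now denotes an $n\times m$ matrix with independent $N(0,B_j)$ rows, independent of the seed and of the earlier $\bar z_l$. For $j=0$, take $\bar z_0=Gw_0(w_0^\top w_0)^{-1/2}B_0^{1/2}$.

Assume \eqref{eq:se} up to the index $j-1$. The $f_l$ are Lipschitz, so the law of large numbers gives
\begin{equation}\label{eq:lln}
d^{-1}u_l^\top u_k\to\mathbf 1_{l=k}B_k\quad(1\le l,k\le j),\qquad d^{-1}z_l^\top u_j\to B_lb_{lj}\quad(0\le l<j).
\end{equation}
Let $\Pi$ be the orthogonal projector onto the columns of $w_0,\dots,w_{j-1}$, and $\Theta$ the one onto the columns of $u_1,\dots,u_{j-1}$. So far, the iteration has revealed only $G\Pi$ and $\Theta G$. Hence $\Theta^\perp G\Pi^\perp=\Theta^\perp\tilde G\Pi^\perp$, where $\tilde G$ is a copy of $G$ independent of the past. By \eqref{eq:amp}, the columns of $G^\top u_l$ lie in the range of $\Pi$ for $l<j$, so $\Theta G\Pi^\perp=0$. Therefore
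$$d^{-1}G^\top u_j=d^{-1}\Pi G^\top u_j+d^{-1}\Pi^\perp\tilde G^\top\Theta^\perp u_j .$$
Since $w_l^\top G^\top u_j=(z_l+u_l)^\top u_j$, the first term is $\sum_{l<j}w_lb_{lj}+o(1)$ by \eqref{eq:se} and \eqref{eq:lln}. In the second term, $d^{-1}\tilde G^\top\Theta^\perp u_j$ has conditionally independent centered Gaussian rows with covariance $(B_j+o(1))/d$, and $\Pi$ has bounded rank. This proves the first part of \eqref{eq:se} for the index $j$. In particular, $|\Pi w_j|=o(1)$.

Next, reveal $G^\top u_j$, and let $\Theta_+$ be the projector onto the columns of $u_1,\dots,u_j$. With a new independent copy $\tilde G$,
$$Gw_j=\Theta_+Gw_j+\Theta_+^\perp G\Pi w_j+\Theta_+^\perp\tilde G\Pi^\perp w_j .$$
For $1\le l\le j$, we have $d^{-1}u_l^\top Gw_j=(w_l+\sum_{k<l}w_kb_{kl})^\top w_j\to\mathbf 1_{l=j}B_j$. With \eqref{eq:lln}, this shows that the first term is $u_j+o(\sqrt n)$. The second term is $o(\sqrt n)$, because $\|G\|=O(\sqrt n)$. Given the past, $\tilde G\Pi^\perp w_j$ has independent centered Gaussian rows with covariance $B_j+o(1)$, and $\Theta_+$ has bounded rank. Normalizing this covariance as for $j=0$ defines $\bar z_j$ and completes the induction.

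\emph{Step 5: conclusion.} By \eqref{eq:se}, $W^\top W\to(1+\e)^{-1}\sum_{j=0}^NB_j=I$. Since $GW=(1+\e)^{-1/2}\sum_j(z_j+u_j)$, the algorithm realizes the law $\nu_N$ of
$$(1+\e)^{-1/2}\Big(\sum_{j=0}^N\bar z_j+\sum_{j=1}^N\eta_j\Big),$$
with $\bar z_j$ and $\eta_j$ as in Step 2. By Step 1 and \eqref{eq:rem}, this vector is within $C(m,\alpha)N^{-1/2}$ of $Z_N+M_N$ in $L^2$. Finally, let $N=N(n)\to\infty$ slowly enough that $\E\|D_GW\|^2\to0$ and that both $W^\top W-I$ and the distance from $\hat\nu_n$ to $\nu_N$ tend to zero in probability. The resulting algorithm is stable and realizes $\nu$. \qed

\end{document}
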